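# Special Lagrangian cones in $\mathbb C^3$ with embedded links of every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge2$ we construct infinitely many pairwise non-congruent embedded special Legendrian surfaces of genus $g$ in $S^5$. Consequently every closed orientable surface of positive genus is the link of an isolated special Lagrangian singularity in $\mathbb C^3$.

## 1. Introduction

A surface $\Sigma\subset S^5$ is *special Legendrian* if the cone over it is special Lagrangian in $\mathbb C^3$ [HL]. If $\Sigma$ is closed and embedded, this cone is area-minimizing and smooth away from its vertex. Such cones are the local models in Joyce's theory of singular special Lagrangian 3-folds [J]. They also underlie Bryant's second order families [B]: apart from products, his families with $S_3$ and $\mathbb Z_3$ symmetry are built from cones. The basic existence question is which surfaces occur as links.

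The following was known.

* In genus zero the cone is a plane [Y, H].
* In genus one there are many examples, starting with the Clifford torus [HL, H, CM].
* Haskins and Kapouleas [HK] constructed infinitely many immersed examples of each odd genus, and also obtained genus four. Embeddedness was not established.
* Heller, Ouyang and Pedit [HOP] recently constructed the first embedded examples of genus greater than one. Their genera are $(k-1)(k-2)/2$ for all sufficiently large $k$.

Thus embedded links were known only for a set of genera of density zero. To my knowledge no example of genus two was known, even immersed. We settle the question.

**Theorem.** *For every $g\ge2$ there is a sequence of closed, connected, embedded, real-analytic special Legendrian surfaces of genus $g$ in $S^5$ whose areas tend to infinity. They converge in Hausdorff distance to the Clifford torus.*

Special Legendrian surfaces are orientable, so the topological classification follows.

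**Corollary.** *A closed connected surface embeds in $S^5$ as the link of a special Lagrangian cone if and only if it is orientable.*

Hopf projection also gives minimal Lagrangian immersions of closed surfaces of every genus in $\mathbb{CP}^2$.

**Method.** We first construct embedded special Legendrian tori with about $N$ sheets over the Clifford torus. An equidistribution argument arranges three properties:

* all sheets are at least $c/N$ apart, in suitably scaled coordinates;
* some sheets are joined by nondegenerate Reeb chords of length at most $C/N$;
* the linearized operator has a uniformly bounded Green function, modulo $\mathfrak{su}(3)$.

We then replace $g-1$ short chords by necks. Away from the necks this moves the surface by only $O(1/(N\log N))$, and the logarithm keeps it embedded.

The neck is the Lagrangian catenoid. For earlier uses of such necks see [La, Bu, J, HK]; for their description by two-valued potentials see [He, Ya]. Solving modulo an approximate kernel and then using a balancing formula follows Kapouleas's method, as in [HK]. The logarithmic relation between chord length and neck size also appears, as a gluing obstruction, in [Li].

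Throughout, $c$ and $C$ are positive constants independent of $N$, and $A\asymp B$ means $cB\le A\le CB$. We write $j^1u=(u,\nabla u)$.

## 2. The equation near the Clifford torus

Let $V=\{x\in\mathbb R^3:\sum x_j=0\}$, and let $\Pi$ be the orthogonal projection onto $V$. Let $\partial_j$ be the derivative along the projection of the $j$-th basis vector, so that $\Delta=\sum\partial_j^2$. Put
$$\Lambda=V\cap2\pi\mathbb Z^3,\qquad \Lambda^*=\Pi\mathbb Z^3=\{\xi\in V:\xi\cdot\Lambda\subset2\pi\mathbb Z\}.$$
The six permutations of $(1,-1,0)$ are called *roots*.

Give $J=(V/\Lambda)\times V\times\mathbb R$ coordinates $(x,p,y)$. Define $\Phi_\varepsilon=(z_1,z_2,z_3)$ by
$$z_j=\sqrt{(1-\varepsilon p_j)/3}\;e^{i(x_j+\varepsilon y/3)}.$$
On any bounded subset of $J$ this is an embedding into $S^5$ for small $\varepsilon>0$. It pulls the standard contact form back to $\frac\varepsilon3(dy-p\cdot dx)$. The image of $\{p=0,\,y=0\}$ is the Clifford torus.

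A Legendrian surface is special if and only if $\operatorname{Im}\Upsilon$ vanishes on it, where $\Upsilon=\sum_{\rm cyc}z_1\,dz_2\wedge dz_3$. Orient $V$ so that $\sum_{\rm cyc}dx_1\wedge dx_2=\sqrt3\,dA$. Set $\beta_j=\frac1{2(1-\varepsilon p_j)}$ and $\eta_j=dx_j+i\varepsilon\beta_j\,dp_j$. Since $d\log z_j=i\eta_j+i\varepsilon\,dy/3$, we get
$$\Phi_\varepsilon^*\operatorname{Im}\Upsilon=-\varepsilon m_\varepsilon\Psi_\varepsilon,\qquad 
\Psi_\varepsilon=\frac{2}{\sqrt3\,\varepsilon\cos\varepsilon y}\operatorname{Im}\Big(e^{i\varepsilon y}\sum_{\rm cyc}\eta_1\wedge\eta_2\Big),$$
where $m_\varepsilon=\frac{\sqrt3}2|z_1z_2z_3|\cos\varepsilon y=\frac16+O(\varepsilon)$. The form $\Psi_\varepsilon$ extends smoothly to $\varepsilon=0$, with
$$\Psi_0=\Theta+2y\,dA.$$
Here $\Theta$ is the constant form, bilinear in $dx$ and $dp$, that restricts to $(\operatorname{div}p)\,dA$ on graphs $p=p(x)$.

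On the 1-jet graph $\{y=u,\ p=\nabla u\}$ of a function $u$,
$$\sum_{\rm cyc}\eta_1\wedge\eta_2=\sqrt3\,{\det}_V(I+i\varepsilon\Pi\beta D^2u)\,dA,\qquad\beta=\operatorname{diag}(\beta_j).$$
Also $\det_V(\Pi\beta)=\frac13\sum_{i<j}\beta_i\beta_j=\frac14\prod_j(1-\varepsilon p_j)^{-1}$. So $\Psi_\varepsilon$ restricts to $F_\varepsilon(u)\,dA$, where $F_\varepsilon(u)=\varepsilon^{-1}F(\varepsilon u)$ and
$$F(f)=\sum_j\frac{\partial_j^2f}{1-\partial_jf}+2\tan f\,\Big(1-\frac{\det D^2f}{4\prod_j(1-\partial_jf)}\Big).$$
With $L_0=\Delta+2$, the Taylor expansion through order three is
$$F(f)=L_0f+\tfrac12\sum\partial_j\big((\partial_jf)^2\big)+\tfrac13\sum\partial_j\big((\partial_jf)^3\big)+\tfrac23f^3-\tfrac12f\det D^2f+\cdots.\tag{1}$$
Note that $F$ takes odd functions to odd functions.

**Lemma 1 (balancing).** *If $S$ is a closed oriented immersed $C^1$ Legendrian surface in $S^5$ and $H$ is a traceless Hermitian form, then $\int_SH\Upsilon=0$.*

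*Proof.* Let $\Omega=dz_1\wedge dz_2\wedge dz_3$. Let $X\in\mathfrak{su}(3)$ be the vector field whose component along the Reeb field $iz$ is $H$. The form $\iota_X\Omega$ is closed on $\mathbb C^3$, hence exact. Since $\Omega$ vanishes on triples of vectors in the contact distribution, $\iota_X\Omega|_S=iH\Upsilon|_S$. Apply Stokes' theorem. ∎

## 3. Two-wave solutions

Fix the orthogonal vectors
$$v=\tfrac13(5,-1,-4),\qquad v'=(1,-3,2).$$
Both are primitive in $\Lambda^*$, and $|v|^2=14/3$, $|v'|^2=14$. Put
$$k=v/4+\kappa v',\qquad l=v/4-\kappa v',\qquad \theta=(\theta_1,\theta_2)=(k\cdot x,\,l\cdot x).$$
We have $|k|^2=|l|^2=2$ when $\kappa$ equals
$$\kappa_0=\sqrt{41/336}=\sqrt{861}/84.$$
Write $k_0,l_0$ for the corresponding vectors.

The group $\Lambda^*+\mathbb Zk+\mathbb Zl$ lies on the parallel lines $\{\frac j{28}v+\nu v':\nu\in\mathbb R\}$, $j\in\mathbb Z$. Let $\mathcal Z$ be the finite set where these lines meet the circle $|\xi|^2=2$. It is given by
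$$\nu^2=\frac{336-j^2}{3\cdot28^2},\qquad|j|\le18 .$$
All these intersections are transverse.

**Lemma 2.** (a) *Each point of $\mathcal Z$ is a root, or has order $7$ in $V/\Lambda^*$, or is one of $\pm k_0,\pm l_0$, or has $\nu\notin\mathbb Q+\mathbb Q\kappa_0$.*

(b) *No two points of $\mathcal Z$ differ by $k_0$ or $l_0$.*

*Proof.* Since $\nu^2$ is rational, $\nu\in\mathbb Q+\mathbb Q\kappa_0$ forces $\nu\in\mathbb Q$ or $\nu\in\mathbb Q\kappa_0$.

In the first case $336-j^2$ is three times a square, so $|j|\in\{6,12,18\}$. These twelve points are the roots $\xi$ and their reflections $\xi-\frac j{14}v$, and the reflections have order $7$. In the second case $336-j^2$ is $287$ times a square, so $|j|=7$ and $\nu=\pm\kappa_0$. This proves (a).

If $\nu^2$ and $(\nu\pm\kappa_0)^2$ are both rational, then $\nu\in\mathbb Q\kappa_0$. Two points as in (b) would therefore both have $\nu\in\{\pm\kappa_0\}$, which is impossible. ∎

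**Lemma 3.** *For small $|\varepsilon|$ there are odd functions $u_\varepsilon$ on $(\mathbb R/2\pi\mathbb Z)^2$, smooth in $(\varepsilon,\theta)$, with the following properties.*

(a) *$u_0=a_1\sin\theta_1+a_2\sin\theta_2$, with $a_1,a_2>0$ and $a_1\ne a_2$. The number $t_*=2\arctan(a_2/a_1)$ satisfies $t_*/\pi\notin\mathbb Q+\mathbb Q\kappa_0$.*

(b) *For $\kappa=\kappa_0-\varepsilon^2$, the function $u(x)=u_\varepsilon(k\cdot x,l\cdot x)$ solves $F_\varepsilon(u)=0$.*

(c) *Let $L$ be the linearization of $F_\varepsilon$ at $u$. For $\varepsilon\neq0$ there are functions $\phi_i(\theta)$ with $L\phi_i=\sin\theta_i$ and $\|\phi_i\|_{C^2}\le C\varepsilon^{-2}$.*

*Proof.* By Lemma 2, at $\kappa=\kappa_0$ the kernel of $L_0$ on odd periodic functions of $\theta$ is spanned by $\sin\theta_1,\sin\theta_2$. Lyapunov–Schmidt reduction gives, for small $A$ and $\kappa$ near $\kappa_0$, a smooth family
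$$f=f_1+O(|A|^2),\qquad f_1=A_1\sin\theta_1+A_2\sin\theta_2,$$
such that $F(f)$ lies in this span. If $A_1=0$, uniqueness shows that $f$ depends only on $\theta_2$, and symmetrically. Hence
$$F(f)=\sum_iA_i\,\mu_i(A,\kappa)\sin\theta_i .$$
Comparing frequencies in (1) gives
$$\mu_i=14(\kappa_0^2-\kappa^2)+\sum_jB_{ij}A_j^2+O\big(|A|^3+|\kappa-\kappa_0||A|^2\big).$$

We compute $B$, taking $\kappa=\kappa_0$. Write $\langle a,b,c\rangle=\sum a_jb_jc_j$, and set
$$s=k\cdot l=-\tfrac{17}{12},\quad Y_1=\langle k,k,k\rangle,\quad Y_2=\langle l,l,l\rangle,\quad Y_\pm=\langle k,l,k\pm l\rangle .$$
The quadratic part of $f$ is
$$f_2=-\frac1{12}\sum_iY_iA_i^2\sin2\theta_i-\frac{A_1A_2}4\sum_\pm\frac{Y_\pm}{1\pm s}\sin(\theta_1\pm\theta_2).$$
On $V$ we have $\sum\xi_j^4=\frac12|\xi|^4$, so $\sum k_j^4=2$ and $\sum k_j^2l_j^2=(2+s^2)/3$. The cubic terms of $F(f)$ then contribute as follows.

| term | coefficient of $\sin\theta_1$ |
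|---|---|
| $\sum\partial_j(\partial_jf_1\,\partial_jf_2)$ | $\frac1{12}Y_1^2A_1^3+A_1A_2^2\sum_\pm\frac{Y_\pm^2}{8(1\pm s)}$ |
| $\frac13\sum\partial_j((\partial_jf_1)^3)$ | $-\frac12A_1^3-\frac{2+s^2}6A_1A_2^2$ |
| $\frac23f_1^3$ | $\frac12A_1^3+A_1A_2^2$ |
| $-\frac12f_1\det D^2f_1$ | $-\frac{4-s^2}4A_1A_2^2$ |

Therefore
$$B_{ii}=\frac{Y_i^2}{12},\qquad B_{12}=B_{21}=\sum_\pm\frac{Y_\pm^2}{8(1\pm s)}+\frac{s^2-4}{12}.$$
The values of $\langle v,v,v\rangle$, $\langle v,v,v'\rangle$, $\langle v,v',v'\rangle$, $\langle v',v',v'\rangle$ are $\frac{20}9,\ 6,\ -\frac{20}3,\ -18$. So
$$Y_{1,2}=-\tfrac{145}{252}\mp\tfrac{15}{14}\kappa_0,\qquad Y_+=\tfrac{10}{21},\qquad Y_-=\tfrac{36}7\kappa_0 .$$
Thus $B_{11}\approx0.0752$, $B_{22}\approx0.0034$, and
$$B_{12}=-\tfrac{10}{147}+\tfrac{3321}{19894}-\tfrac{287}{1728}\approx-0.0672 .$$
In particular $\det B<0$.

Put $A=\varepsilon a$ and $\kappa=\kappa_0-\varepsilon^2$. Then $\varepsilon^{-2}\mu_i=28\kappa_0+\sum_j B_{ij}a_j^2+O(\varepsilon)$. At $\varepsilon=0$ this has a nondegenerate zero, given by
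$$a_1^2=\frac{28\kappa_0(B_{22}-B_{12})}{-\det B}>0,\qquad a_2^2=\frac{28\kappa_0(B_{11}-B_{12})}{-\det B}>a_1^2 .$$
The implicit function theorem gives (b), with $u_\varepsilon=f/\varepsilon$.

At this solution, differentiation in $A_j$ gives
$$L(\partial f/\partial A_j)=\sum_i\big(2\varepsilon^2a_iB_{ij}a_j+O(\varepsilon^3)\big)\sin\theta_i .$$
Inverting this matrix proves (c).

Finally,
$$\cos t_*=\frac{B_{22}-B_{11}}{B_{11}+B_{22}-2B_{12}}$$
is a nonzero rational multiple of $\sqrt{861}$. If $t_*/\pi$ were rational, then $4\cos^2t_*$ would be a rational algebraic integer, hence one of $1,2,3,4$. This is impossible. Since $e^{it_*}$ is algebraic, the Gelfond–Schneider theorem shows that $t_*/\pi$ is not an algebraic irrational either. ∎

## 4. Embedded tori with short chords

### Comparing sheets

Since $k+l=v/2$, each $\gamma\in\Lambda$ satisfies
$$(k\cdot\gamma,\ l\cdot\gamma)\equiv(t,\ \iota\pi-t)\pmod{2\pi}$$
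for some $|t|\le\pi$ and $\iota\in\{0,1\}$. We call $\iota$ the *type* of $\gamma$. The vector $2\pi(0,1,-1)$ has type $1$.

Put $\mathbf e=v'/(14\kappa)$, so that $\theta(\mathbf e)=(1,-1)$. If $\gamma$ has type $0$, then $u(x+\gamma)=u(x+t\mathbf e)$.

Differences of translates of $u$ are described by
$$G_\iota(\theta,t,\varepsilon)=u_\varepsilon\big(\theta+\tfrac12(t,\iota\pi-t)\big)-u_\varepsilon\big(\theta-\tfrac12(t,\iota\pi-t)\big).$$
These functions are even in $\theta$. At $\varepsilon=0$,
$$G_0=2\sin\tfrac t2\,(a_1\cos\theta_1-a_2\cos\theta_2),\qquad G_1=2a_1\sin\tfrac t2\cos\theta_1+2a_2\cos\tfrac t2\cos\theta_2 .$$

The function $G_0/t$ is smooth. Because $a_1\ne a_2$, its 1-jet in $\theta$ never vanishes for $\varepsilon=0$ and $|t|\le\pi$. Hence for small $\varepsilon$,
$$|j^1u(x+t\mathbf e)-j^1u(x)|\ge c|t|\qquad(|t|\le\pi).\tag2$$

At $\varepsilon=0$ the 1-jet of $G_1$ vanishes at exactly four points $(\theta^i,t)$. They have $t=\pm t_*$ and $\theta^i\in\{0,\pi\}^2$. At each of them $D_\theta^2G_1$ is nondegenerate and $\partial_tG_1\neq0$. By evenness, $\theta^i$ is a critical point of $G_1$ for all $t$ and $\varepsilon$. So the four zeros continue as $(\theta^i,t_i(\varepsilon))$, where
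$$t_i(\varepsilon)=\pm t_*+c_i\varepsilon+O(\varepsilon^2),\qquad c_i\in\mathbb R.$$
By nondegeneracy and compactness,
$$|G_1|+|\nabla_\theta G_1|\ge c\min_i|t-t_i(\varepsilon)|\qquad(|t|\le\pi).\tag3$$

### Choosing a rational $\kappa$

**Lemma 4.** *Fix finitely many real pairs $(b_i,b_i')$ with $b_i\notin\mathbb Q+\mathbb Q\kappa_0$. There is $\eta>0$ such that, for every $\sigma_0\in(0,\frac1{16})$, there are coprime pairs $(m,N)$ with $N$ arbitrarily large, $7\nmid N$, and*
$$\sigma:=N\kappa_0-m\in[\sigma_0,2\sigma_0],\qquad \operatorname{dist}\big(b_iN+b_i'\sqrt{N\sigma},\ \mathbb Z\big)\ge\eta\quad\text{for all }i.$$

*Proof.* Let $\mathcal A_X$ be the set of integer pairs with $X<N\le2X$ and $\sigma\in[\sigma_0,2\sigma_0]$. By Weyl's theorem $|\mathcal A_X|\sim\sigma_0X$, and $\mathcal A_X$ equidistributes modulo any fixed integer. So for fixed $\ell_0$, the pairs with $7\nmid N$ and no common prime factor $\le\ell_0$ have limiting proportion at least $\frac67\cdot\frac6{\pi^2}>\frac12$.

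Suppose a pair is divisible by $\ell$. The quotient pair has $0<N\le2X/\ell$ and $0<\sigma\le2\sigma_0/\ell$. Since $\kappa_0$ is a quadratic irrational, these values of $\sigma$, together with $0$, are $c\ell/X$-separated. There are thus at most $C\sigma_0X/\ell^2$ such pairs, with $C$ absolute. Summing over $\ell>\ell_0$ with $\ell_0$ large, we find that for large $X$ at least a quarter of $\mathcal A_X$ consists of coprime pairs with $7\nmid N$.

It remains to show that each phase $bN+b'\sqrt{N\sigma}$ equidistributes modulo $1$ on $\mathcal A_X$. If there are $I$ phases, we can then take $\eta=1/(10I)$.

For $b'=0$ this is Weyl's theorem, since $1,\kappa_0,b$ are rationally independent.

For $b'\ne0$, choose a continued fraction convergent $m'/N'$ of $\kappa_0$ with $N'\asymp X^{1/2}$ and $\sigma'=N'\kappa_0-m'<0$. Then $|\sigma'|\le1/N'$. On $\mathcal A_X$ the integer $Nm'-mN'=\sigma N'-\sigma'N$ takes $O(X^{1/2})$ values. Its level sets are progressions with difference $(m',N')$ and length $O(X^{1/2})$. Along each progression the second derivative of $\sqrt{N\sigma}$ is
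$$-\tfrac14\sqrt{N\sigma}\,\big(N'/N-\sigma'/\sigma\big)^2,$$
which has absolute value $\asymp X^{-1/2}$.

Van der Corput's estimate [T, Theorem 5.9] says that if $|f''|\asymp\lambda$ on an interval of length $Y$, then $\sum e^{2\pi if(n)}=O(Y\lambda^{1/2}+\lambda^{-1/2})$. Hence every nontrivial Weyl sum is $O(X^{1/4})$ on each progression, and $O(X^{3/4})$ on $\mathcal A_X$. Weyl's criterion completes the proof. ∎

We apply Lemma 4 to the following pairs:

* the four pairs $(\pm2t_*/\pi,\ 2c_i/\pi)$;
* the pairs $(56\nu,0)$, for the points of $\mathcal Z$ with $\nu\notin\mathbb Q+\mathbb Q\kappa_0$.

The small constant $\sigma_0$ will be fixed in §5, and afterwards $N\to\infty$. Set
$$\kappa=m/N,\qquad\varepsilon=\sqrt{\sigma/N},\qquad\Gamma=\Lambda^*+\mathbb Zk+\mathbb Zl\subset\tfrac1{4N}\Lambda^* .$$
Then $\kappa=\kappa_0-\varepsilon^2$. Let $\Lambda_N=\{\gamma\in\Lambda:k\cdot\gamma,\ l\cdot\gamma\in2\pi\mathbb Z\}$. The solution $u$ is a function on the torus $E=V/\Lambda_N$, whose frequency lattice is $\Gamma$.

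**Proposition 5.** *For small $\sigma_0$ and large $N$, we have $\operatorname{Area}(E)\asymp N$ and the following statements. The constants do not depend on $\sigma_0$.*

(a) *$|j^1u(x+\gamma)-j^1u(x)|\ge c/N$ for all $x$ and all $\gamma\in\Lambda\setminus\Lambda_N$.*

(b) *There are $x_\pm\in V$, differing by an element of $\Lambda$ of type $1$, such that $\nabla u(x_+)=\nabla u(x_-)$ and*
$$h:=u(x_-)-u(x_+)\asymp\frac1N,\qquad|\det(D^2u(x_+)-D^2u(x_-))|\ge c,\qquad|\mathbf e\cdot\nabla u(x_\pm)|\ge c .$$

(c) *Every point of $\mathcal Z$, other than the roots and $\pm k_0,\pm l_0$, has distance at least $c/N$ from $\Gamma$.*

*Proof.* The parameter $t$ of any $\gamma\in\Lambda$ lies in $\frac\pi{2N}\mathbb Z$. Adding multiples of $2\pi v'$ to $\gamma$ preserves its type and shifts $t$ by multiples of $28\pi m/N$. These shifts form a subgroup of $\mathbb R/2\pi\mathbb Z$ of order at least $N/2$. So $N/2\le[\Lambda:\Lambda_N]\le8N$, which gives the area.

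We have
$$\tfrac{2N}\pi t_i(\varepsilon)=\pm\tfrac{2t_*}\pi N+\tfrac{2c_i}\pi\sqrt{N\sigma}+O(\sigma_0).$$
For small $\sigma_0$ this is at distance at least $\eta/2$ from $\mathbb Z$. Now (a) follows from (2) and (3).

For (b), choose $\gamma$ of type $1$ with $|t-t_1(\varepsilon)|\le C/N$. Take the two points compared by $G_1$ at its critical point $\theta^1$, labelled so that $h>0$. At these points $\partial_tG_1=\mathbf e\cdot\nabla u(x_\pm)$. All the assertions follow from the properties of $G_1$ above.

For (c), points of order $7$ have distance at least $c/N$ from $\frac1{4N}\Lambda^*$, because $7\nmid N$. For the remaining points, the $\nu$-coordinates of $\Gamma$ lie in $\frac1{56N}\mathbb Z$, and Lemma 4 applies. ∎

## 5. A uniform linear estimate

For functions on $E$ define
$$\|q\|_{(1)}=\int_E\|q\|_{L^2(B_1(x))}\,dx,\qquad\|q\|_{(\infty)}=\sup_x\|q\|_{L^2(B_1(x))},\qquad\|\psi\|_*=\sup_x\|\psi\|_{H^2(B_1(x))}.$$
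Then $\|q\|_{(\infty)}\le C\|q\|_{(1)}\le CN\|q\|_{(\infty)}$.

Let $W$ be the 8-dimensional space spanned by $\cos\theta_1$, $\cos\theta_2$, and the functions $\cos(\xi\cdot x)$, $\sin(\xi\cdot x)$ for roots $\xi$.

**Proposition 6.** *If $\sigma_0$ is fixed small enough, then for large $N$ there is a linear map $q\mapsto(\psi,w)\in H^2(E)\times W$ with*
$$L\psi=q+w,\qquad\|\psi\|_*+N\|w\|_{L^\infty}\le C\|q\|_{(1)} .$$

*Proof.* Let $\mathcal K=W\oplus\operatorname{span}(\sin\theta_1,\sin\theta_2)$. Let $\mathcal G$ be $L_0^{-1}$ on $\mathcal K^\perp$ and zero on $\mathcal K$. By (1),
$$L=L_0+\varepsilon M+\varepsilon^2M',\qquad M\psi=\sum_j\partial_j(\partial_ju_0\,\partial_j\psi).$$
Here $u_0$ is evaluated at $\theta(x)$, and $M'$ is a second order operator with bounded coefficients. The operator $M$ shifts frequencies by $\pm k$ and $\pm l$.

Fix a smooth even cutoff $\chi$ on $V$, equal to $1$ near $\mathcal Z$ and supported in small discs around its points. Let $\mathcal P$ be the Fourier multiplier with symbol $\chi$. If the discs are small enough, Lemma 2(b) gives
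$$\mathcal PM\mathcal P=0.\tag4$$
Until Step 4, all constants are independent of $\sigma_0$.

*Step 1: the nonresonant part.* Put $R=\mathcal G(1-\mathcal P)$. On $\Gamma$ its symbol agrees with a fixed smooth function on $V$ that equals $(2-|\xi|^2)^{-1}$ for large $\xi$. So $R$ is convolution with a fixed integrable kernel on $V$. Using $L_0R=1-\mathcal P$ and interior estimates, we obtain
$$\|Rq\|_*\le C\|q\|_{(\infty)},\qquad\|MRq\|_{(1)}\le C\|q\|_{(1)} .$$

*Step 2: the resonant part.* We claim that
$$\|\mathcal G\mathcal Pq\|_*\le C\|q\|_{(1)}.\tag5$$
It suffices to bound the kernel of $\mathcal{GP}$ and its first two derivatives uniformly.

Near $\xi_0\in\mathcal Z$, the points of $\Gamma$, if there are any, have the form $\xi_0+(n+b)sv'$ with $n\in\mathbb Z$, $|b|\le\frac12$ and $\frac1{4N}\le s\le\frac2N$. The line is transverse to the circle. So, up to a unimodular factor, their contribution to the kernel is
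$$\frac1{s\operatorname{Area}(E)}\sum_n\frac{\chi_1((n+b)s)}{n+b}\,e^{ins\,v'\cdot x},$$
where $\chi_1$ is a fixed smooth compactly supported function. Derivatives of the kernel have the same form. The prefactor is bounded.

If $\xi_0$ is a root or one of $\pm k_0,\pm l_0$, the term $n=0$ belongs to $\mathcal K$ and is omitted. Here we use $|\kappa-\kappa_0|<\frac1{8N}$. For the other $\xi_0$ that term is bounded, by Proposition 5(c).

The remaining terms have $0<|n|\le C/s$, and their coefficients are $\chi_1(0)/n+O(s+n^{-2})$. The sums $\sum_{0<|n|\le n_0}e^{int}/n$ are bounded uniformly in $t$ and $n_0$. This proves (5).

*Step 3: solving modulo $\mathcal K$.* Suppose that $\psi\perp\mathcal K$ and $L\psi=q+w'$ with $w'\in\mathcal K$. Put $q_1=q-\varepsilon M\psi-\varepsilon^2M'\psi$. Then $\psi=\mathcal Gq_1$, so $(1-\mathcal P)\psi=Rq_1$. By (4), $\mathcal PM\psi=\mathcal PMRq_1$. Therefore $\mathcal Pq_1=\mathcal Pq_2$, where
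$$q_2=q-\varepsilon MRq+\varepsilon^2\big(MR(M+\varepsilon M')-M'\big)\psi .$$
Since $N\varepsilon^2\le2\sigma_0$,
$$\|q_2\|_{(1)}\le C\|q\|_{(1)}+C\sigma_0\|\psi\|_* .$$
From $\psi=\mathcal{GP}q_2+Rq_1$ we get
$$\|\psi\|_*\le C\|q\|_{(1)}+C(\sigma_0+\varepsilon)\|\psi\|_* .$$
Fix $\sigma_0$ so small that the last term can be absorbed. The function $-w'$ is the orthogonal projection of $q_2$ to $\mathcal K$, so $\|w'\|_{L^\infty}\le C\|q\|_{(1)}/N$.

The compression of $L$ to $\mathcal K^\perp$ is Fredholm of index zero, and we have shown that it is injective. So such a pair $(\psi,w')$ exists for every $q$.

*Step 4.* Remove the $\sin\theta_i$ components of $w'$ using Lemma 3(c). This changes $\psi$ by at most $C\|q\|_{(1)}/(N\varepsilon^2)$ in $C^2$, and $N\varepsilon^2\ge\sigma_0$. ∎

## 6. Adding handles

Fix $g\ge2$. From now on constants may depend on $g$ and $\sigma_0$. Note that $\varepsilon\asymp N^{-1/2}$.

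### The initial surface

The function $u$ has period $2\pi\mathbf e$. So the pairs of points $x_\pm+2\pi j\mathbf e$, for $j=1,\dots,g-1$, all have the same local data. We call these points of $E$ the *feet*.

The two feet of a pair have the same image in $V/\Lambda$. Since $\kappa_0$ is irrational, the images of different pairs stay a fixed distance apart as $N\to\infty$. Fix a small $\rho>0$ such that the discs of radius $3\rho$ about these $g-1$ images are disjoint. We perform the same construction at each pair.

Let $z$ be an isometric complex coordinate on $V$. Write
$$u_\pm(z)=u(x_\pm+z)=\bar u(z)\pm D(z).$$
The equation gives $L_0u_\pm=O(\varepsilon)$, with all derivatives. Hence $\Delta D(0)=O(\varepsilon)$. By Proposition 5(b), after rotating $z$,
$$D=-\frac h2+\frac\lambda2\operatorname{Re}z^2+D_1,\qquad\lambda\asymp1,\qquad D_1=O(\varepsilon|z|^2+|z|^3),$$
with the corresponding bounds on derivatives of $D_1$.

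Define a small $\delta>0$, and numbers $T$ and $\tau$, by
$$T=\log(1/\delta),\qquad\tau=\lambda\delta^2,\qquad\tau T=h .$$
Then
$$T\asymp\log N,\qquad\tau\asymp\frac1{NT},\qquad\delta=o(\varepsilon),\qquad\varepsilon T^2\to0.$$

Introduce rescaled coordinates $(Z,P,U)$ on $J$ by
$$z=\delta Z,\qquad p=\nabla\bar u(z)+\lambda\delta P,\qquad y=\bar u(z)+\tau U .$$
The contact form becomes $\tau(dU-P\cdot dZ)$. Since $L_0\bar u=O(\varepsilon)$, on bounded sets we have
$$\tau^{-1}\Psi_\varepsilon=\Theta(dZ,dP)+O(\varepsilon),\tag6$$
with all derivatives.

The model neck is the Legendrian cylinder
$$\mathcal C:\quad Z=\cosh\zeta,\qquad P=\overline{\sinh\zeta},\qquad U=\operatorname{Re}\big(\tfrac14\sinh2\zeta-\tfrac12\zeta\big),\qquad\zeta=s+i\vartheta\in\mathbb C/2\pi i\mathbb Z .$$
Its projection to $(Z,P)$-space is embedded. The form $\Theta$ vanishes on it, because $U$ is a two-valued harmonic function of $Z$. On the sheet $s>0$ define the harmonic function
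$$b(z)=U-\tfrac12\operatorname{Re}Z^2+\tfrac T2=\tfrac12(T-s)-\tfrac14-\tfrac14\operatorname{Re}e^{-2\zeta}.$$
Because $\tau T=h$, the two sheets of $\mathcal C$ are the 1-jet graphs of $u_\pm\pm(\tau b-D_1)$.

We use three standard radial cutoffs near the feet, extended by constants elsewhere:

* $\chi_\delta$ is $0$ for $|z|\le3\delta$ and $1$ for $|z|\ge4\delta$;
* $\chi_\rho$ is $1$ for $|z|\le\rho/2$ and is supported in $|z|<\rho$;
* $\chi_o$ is $0$ for $|z|\le\rho$ and $1$ for $|z|\ge2\rho$.

Modify the 1-jet graph of $u$ over the two discs $|z|\le\rho$ as follows. Over $|z|\le3\delta$, use $\mathcal C$. Over $2\delta\le|z|\le\rho$, use the 1-jet graphs of
$$u_\pm\pm\big(\tau\chi_\rho b-(1-\chi_\delta)D_1\big).$$
The result is a closed connected immersed Legendrian surface $S$ in $J$. Its projection to $V/\Lambda$ is a branched covering with two simple branch points for each pair of feet. So $S$ is oriented and has genus $g$.

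We call the annuli $\{|z|\le\rho\}\subset S$ the *necks*, and the annuli $\{|z|\le4\delta\}$ the *cores*. Near the necks put $r=\delta+|z|\asymp\delta\cosh s$.

Give $S$ a conformal metric that equals $|d\zeta|^2$ on the necks and the flat metric outside $|z|\le2\rho$, interpolating in between. These metrics have uniformly bounded geometry. Let $|\cdot|_j$ denote the $C^{j,1/2}$ norm on a ball of small fixed radius, regarded as a function of the centre. For a 2-form $\omega$ put
$$\|\omega\|=\int_S|\omega|_0\,d\mathrm{vol},\qquad\|\omega\|'=\|\omega\|+\sup_{\rm necks}r^{-3/2}|\omega|_0 .$$
Note that $\sup|\omega|_0\le C\|\omega\|$. We still write $dA$ for the pullback of the flat area form. On the necks $|dA|_0\le Cr^2$.

### Perturbations

We associate a Legendrian immersion $S_\varphi$ of $S$ to each $\varphi\in C^{2,1/2}(S)$ whose differential is small on the cores. Outside $|z|\le2\delta$, add $\tau\varphi$ to the graphing function.

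On the cores we use Weinstein's theorem [W, Theorem 7.1]. It says that a Lagrangian foliation transverse to a Lagrangian submanifold determines a unique germ of symplectic identification with its cotangent bundle, fixing the submanifold and taking leaves to fibres.

Along the $(Z,P)$-projection of $\mathcal C$, choose transverse affine Lagrangian planes, equal to the planes $Z=\text{const}$ where $|Z|\ge3/2$. This is possible because Lagrangian complements form an affine space. The planes foliate a neighbourhood. The resulting chart lifts to a contact chart from $J^1\mathcal C$ that commutes with translation in $U$. Use the 1-jet graph of $\varphi$ in this fixed chart. Where $|Z|>3/2$ this just adds $\varphi$ to $U$, so the two definitions agree.

Let $\mathcal N(\varphi)$ be the pullback of $\tau^{-1}\Psi_\varepsilon$ by $S_\varphi$. Define
$$\mathcal L\varphi=d{*}d\varphi+2\varphi\,dA+\chi_o\,(L-L_0)\varphi\,dA .$$
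Let $\omega_0=\pm\chi_\delta L_0(\chi_\rho b)\,dA$ on the two halves of each neck, and $\omega_0=0$ elsewhere. Since $b$ is harmonic and $|b|_2\le C|\log r|$, we have $\|\omega_0\|'\le C$. Define the remainder $\mathcal R$ by
$$\mathcal N(\varphi)=\omega_0+\mathcal L\varphi+\mathcal R(\varphi).$$

**Lemma 7.** *Fix $K$. For functions satisfying $\sup|\varphi|_2\le K$ and $\sup_{\rm cores}|d\varphi|_1\le K/T$, and for large $N$,*
$$\|\mathcal R(\varphi)\|\le C_K(\varepsilon T+T^{-2}),$$
$$\|\mathcal R(\varphi)-\mathcal R(\varphi')\|\le C_K\big(\varepsilon T\sup|\varphi-\varphi'|_2+T^{-1}\sup|d(\varphi-\varphi')|_1\big).$$

*Proof.* Write $F_\varepsilon=L_0+\varepsilon H_\varepsilon$, where $H_\varepsilon$ is a smooth function of $\varepsilon$ and the 2-jet. There are three regions.

*Outside $|z|\le2\rho$.* Here $\mathcal R=\tau^{-1}\big(F_\varepsilon(u+\tau\varphi)-\tau L\varphi\big)dA$. Its local norm and its Lipschitz constant are $O(\varepsilon\tau)$. The region has area $O(N)$, and $\tau N\le C$.

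*The region $4\delta\le|z|\le2\rho$.* Here $S_\varphi$ is the graph of $u_\pm+\tau\psi$, with $\psi=\varphi\pm\chi_\rho b$, and
$$\mathcal R=\varepsilon\tau^{-1}\big(H_\varepsilon(u_\pm+\tau\psi)-H_\varepsilon(u_\pm)\big)dA-\chi_o(L-L_0)\varphi\,dA .$$
The Euclidean 2-jet of $\psi$ is $O(r^{-2})$ in the local Hölder norm. Moreover $\tau r^{-2}\le C$ and $|dA|_0\le Cr^2$. So the local norm and the Lipschitz constant of $\mathcal R$ are $O(\varepsilon)$. The region has area $O(T)$.

*The cores.* The pullback of $\Theta$ to the perturbation of $\mathcal C$ by $\varphi$ is a fixed smooth function of $d\varphi$ and $\nabla d\varphi$, vanishing at $\varphi=0$. Its linearization is $d{*}d\varphi$. Indeed, away from the two branch points the perturbation is, to first order and up to reparametrization, the graph of $U+\varphi$. Reparametrization contributes nothing, because $\Theta|_{\mathcal C}=0$. The identity extends to the branch points by continuity.

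In rescaled coordinates $S$ differs from $\mathcal C$ by $O(\varepsilon)$. Also $\omega_0$ and $dA$ are $O(\delta^2T)=O(\varepsilon)$ here. By (6), $\mathcal R$ is therefore a sum of two terms. One is at least quadratic in $(d\varphi,\nabla d\varphi)$. The other has size and Lipschitz constant $O(\varepsilon)$. The cores have bounded area.

Adding the three contributions proves the lemma. ∎

**Lemma 8.** *For large $N$ there is a linear map $\omega\mapsto(\mathcal S\omega,w)$, with $w\in W$, such that*
$$\mathcal L\mathcal S\omega=\omega+\chi_ow\,dA,\qquad\sup|\mathcal S\omega|_2\le CT\|\omega\|,\qquad\sup|d\mathcal S\omega|_1\le C\|\omega\|.$$
*There are also $\varphi_0$ and $w_0\in W$ with $\mathcal L\varphi_0=-\omega_0+\chi_ow_0\,dA$, such that $\varphi=\varphi_0$ satisfies*
$$\sup|\varphi|_2\le C,\qquad|d\varphi|_1\le C(r+1/T)\ \text{ on the necks.}\tag7$$

*Proof.* *Step 1: sources with $\|\omega\|'\le1$.* Write $\chi_\delta\omega=q\,dA$, and regard $q$ as a function on $E$. Near the feet $|q|\le C|z|^{-1/2}$. So $\|q\|_{(1)}\le C$, and $q$ is locally bounded in $L^3$.

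Let $(\psi,w)$ be given by Proposition 6. Interior $W^{2,3}$ estimates bound $\psi$ in $C^1$. Let $\psi_\pm$ be its values at the two feet of a neck. Schauder estimates bound $\psi$ in $C^{2,1/2}$ away from the feet. Applied on rescaled annuli, they give $|\psi-\psi_\pm|_2\le Cr$ for $3\delta\le|z|\le\rho$.

Interpolate between the two values by a function $a(s)$, depending linearly on $\psi_\pm$, such that
$$a=\psi_\pm\ \text{ for }\pm s\ge T/2,\qquad|a^{(j)}|\le C_jT^{-j}.$$
Put $\varphi=\chi_\delta(\psi-\psi_\pm)+a(s)$ on the two halves of each neck, and $\varphi=\psi$ elsewhere. Then (7) holds.

The error $\mathcal L\varphi-\omega-\chi_ow\,dA$ has the following contributions in the norm $\|\cdot\|$:

* $O(\delta)$ from the cutoff $\chi_\delta$ and from $2(a-\psi_\pm)\,dA$;
* $O(\varepsilon T)$ from $(1-\chi_o)(L-L_0)\psi$;
* $O(1/N)$ from $(1-\chi_o)w$;
* $O(1/T)$ from $a''$.

So the error is $O(1/T)$.

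*Step 2: sources with $\|\omega\|\le1$.* For each neck, solve $d{*}d\phi=\chi_\rho\omega$ on the infinite cylinder by convolution with its Green function. That function is $|s|/4\pi$ plus an exponentially decaying term with a logarithmic singularity. Hence $|d\phi|_1\le C$.

Subtract an affine function of $s$ so that $\phi$ has mean zero on the two circles $s=\pm(T+\log2\rho)$ at the ends of the neck. The slope subtracted is bounded. So we still have $|d\phi|_1\le C$, and now $|\phi|_2\le C|\log r|\le CT$ on the neck.

On $|z|\le\rho/2$ the form $\omega-\mathcal L(\chi_\rho\phi)$ equals $-2\phi\,dA$. It follows that $\|\omega-\mathcal L(\chi_\rho\phi)\|'\le C$. Apply Step 1 to this form and add $\chi_\rho\phi$ to the result.

This gives a linear approximate right inverse, modulo $\chi_oW\,dA$, with the stated bounds and with error $O(1/T)$ in operator norm. A Neumann series gives $\mathcal S$.

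To obtain $\varphi_0$, apply Step 1 to $-\omega_0$ and remove the $O(1/T)$ error with $\mathcal S$. This preserves (7). ∎

### Solving the equation

Consider the map
$$\omega\longmapsto-\mathcal R(\varphi_0+\mathcal S\omega)$$
on the ball $\|\omega\|\le1/T$. By Lemma 8, the hypotheses of Lemma 7 hold there with a fixed $K$. The image has norm at most $C(\varepsilon T+T^{-2})=o(1/T)$. The Lipschitz constant is at most $C(\varepsilon T^2+1/T)=o(1)$.

So the map has a fixed point $\omega$. The function $\varphi=\varphi_0+\mathcal S\omega$ satisfies (7), and
$$\mathcal N(\varphi)=\chi_ow\,dA\qquad\text{for some }w\in W .$$

We show that $w=0$. On the support of $\chi_o$, the surface $S_\varphi$ has
$$p=a_1k\cos\theta_1+a_2l\cos\theta_2+o(1).$$
In ambient coordinates,
$$p_j=(1-3|z_j|^2)/\varepsilon,\qquad 3z_i\bar z_j=e^{i(x_i-x_j)}+O(\varepsilon)\quad(i\neq j).$$
Hence there is a traceless Hermitian form $H$ with $H=w+o(1)\|w\|_{L^\infty}$ uniformly on that support. Lemma 1 gives
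$$0=\int_Sm_\varepsilon H\chi_ow\,dA=\tfrac16\int_Ew^2\,dA+o(N)\|w\|_{L^\infty}^2 .$$
By orthogonality of characters, $\int_Ew^2\,dA\ge cN\|w\|_{L^\infty}^2$. Therefore $w=0$.

Thus $\Phi_\varepsilon\circ S_\varphi$ is a $C^{1,1/2}$ special Legendrian immersion of a closed surface of genus $g$. Its cone is minimal, so its sheets are real-analytic by Morrey's regularity theorem; see [HL, §III.2].

## 7. Embeddedness

The surfaces $S_\varphi$ lie in a fixed bounded subset of $J$. So it suffices to show that $S_\varphi$ is injective. Call the part $|z|\le T^{-1/2}$ of a neck its *inner region*.

**Two points outside the inner regions.** There $S_\varphi$ is the 1-jet graph of a function on a subset of $E$. By (7) and the formula for $b$, this function differs from $u$ in $C^1$ by
$$O(\tau T^{1/2})=o(1/N).$$
By Proposition 5(a), no two such points have the same image.

**Two points in inner regions.** Different inner regions lie over disjoint discs of $V/\Lambda$, so consider just one. In the coordinates $(Z,P)$, its core converges in $C^1$ to an embedded compact annulus. So the core is embedded.

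Points with parameter $|z|\le2\delta$ remain over $|z|<3\delta$. Points with parameter $|z|\ge2\delta$ keep their $z$-coordinate. The two such points over a given $z$ have $p$-coordinates at distance $2\lambda\delta|\sinh\zeta|+o(r)\ge cr$. So each inner region is embedded.

**One point of each kind.** We first show that, uniformly for points $(z,p,y)$ in the image of an inner region and for either sign,
$$|p-\nabla u_\pm(z)|=o(1),\qquad|y-u_\pm(z)|=o\big(|p-\nabla u_\pm(z)|\big).\tag8$$

By symmetry, consider the sign $+$. On the initial surface,
$$p-\nabla u_+=-\lambda\delta\,\overline{e^{-\zeta}}+(\text{a bounded multiple of }\nabla D_1).$$
The last term is $o(r)$, and it vanishes on the half $s>0$ outside the core. By (7), passing to $S_\varphi$ changes $p-\nabla u_+$ by $o(\tau/r)$. Hence $|p-\nabla u_+|\asymp\delta e^{-s}$. Together with the formula for $b$, this gives
$$\begin{aligned}
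s\ge0:&\qquad|p-\nabla u_+|\asymp\tau/r,&&|y-u_+|\le C\tau|\log r|,\\
s\le0:&\qquad|p-\nabla u_+|\asymp r,&&|y-u_+|\le C(\tau T+r^2).
\end{aligned}$$
Since $\delta\le r\le2T^{-1/2}$, this proves (8).

Now suppose that such a point is also the image of a point outside the inner regions. That second point lies over the same $z$, so it belongs to a sheet other than the two joined by the neck. Before perturbation this sheet is the graph of $u(x_++\gamma+z)$, for some $\gamma\in\Lambda$.

Since $x_+-x_-$ has type $1$, one of $\gamma$ and $\gamma+x_+-x_-$ has type $0$. Neither lies in $\Lambda_N$. So for one choice of sign the sheet is the graph of $u_\pm(z+t\mathbf e)$, with $\frac\pi{2N}\le|t|\le\pi$. It has been perturbed by $O(\tau)=o(|t|)$ in $C^1$. The assumed coincidence therefore says
$$(y,p)=j^1u_\pm(z+t\mathbf e)+o(|t|).$$
By (2) and the first part of (8), $t=o(1)$. Also $z=o(1)$, and $|\mathbf e\cdot\nabla u(x_\pm)|\ge c$ by Proposition 5(b). Taylor's theorem now gives
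$$|y-u_\pm(z)|\ge c|t|,\qquad|p-\nabla u_\pm(z)|\le C|t| .$$
This contradicts the second part of (8).

**Conclusion.** For all large $N$ in our sequence, $\Sigma_N=\Phi_\varepsilon(S_\varphi)$ is an embedded special Legendrian surface of genus $g$. Away from the necks its induced metric is $(\frac13+o(1))|dx|^2$, so $\operatorname{Area}(\Sigma_N)\ge cN$. The surface $S_\varphi$ is bounded in $J$, and its projection onto $V/\Lambda$ is surjective. So $\Sigma_N$ lies within Hausdorff distance $O(\varepsilon)$ of the Clifford torus. This proves the Theorem. ∎
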